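# The growth of Tate–Shafarevich groups in $\mathbb Z_p$-extensions, for arbitrary reduction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an Iwasawa-type formula for the Tate–Shafarevich groups of any abelian variety in any $\mathbb Z_p$-extension of a number field in which the Selmer corank stays bounded. There is no condition on $p$, on its ramification, or on the reduction type. Without any hypothesis, we prove a structure theorem for the Selmer groups of the twists by characters of order $p^n$. The main tool is a Coleman map for an arbitrary ramified $\mathbb Z_p$-extension of a $p$-adic field.

## 1. Introduction

Let $A$ be an abelian variety over a number field $F$, let $p$ be a prime, and let $F_\infty=\bigcup F_n$ be a $\mathbb Z_p$-extension of $F$. Write $\operatorname{Sel}$ for the $p^\infty$-Selmer group, and put
$$s_n=\operatorname{corank}_{\mathbb Z_p}\operatorname{Sel}(A/F_n),\qquad p^{e_n}=\big|\text{Ш}(A/F_n)[p^\infty]/\mathrm{div}\big|.$$
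If Ш is finite, these are the Mordell–Weil rank and the order of the $p$-part of Ш. The basic question is whether $e_n$ obeys an analogue of Iwasawa's class number formula.

### Known results

For good ordinary reduction and cotorsion Selmer group, $e_n=\mu p^n+\lambda n+\nu$ for $n\gg0$, by Mazur [Ma] and Greenberg [Gr]. At non-ordinary primes Mazur's control theorem fails. The main cases in which a formula is known are the following.

* **Elliptic curves over $\mathbb Q$, good supersingular reduction, cyclotomic tower:** Kurihara [Ku], Perrin-Riou [PR], Kobayashi [Ko] and Sprung [Sp]. The constants are rational and depend on the parity of $n$.
* **Elliptic curves and varieties of $\mathrm{GL}_2$-type over other fields,** assuming good reduction, splitting conditions on $p$, and cotorsion of signed Selmer groups: Iovita–Pollack [IP], Lei–Lim [LL] and Işık–Lei [IL2].
* **Anticyclotomic towers with $a_p=0$:** Lei–Lim–Müller [LLM] for split $p$, and Burungale–Kobayashi–Ota [BKO1], Müller [Mü] and Işık–Lei [IL1] for inert $p$.
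* **Additive, potentially supersingular reduction:** quadratic twists of the first case, and certain curves with CM by $\mathbb Q(\sqrt{-1})$ or $\mathbb Q(\sqrt{-3})$, by Forrás–Lei [FL].

There are also results on ranks when $p$ ramifies [Ki, BKNO]. The general question has remained open even for elliptic curves over $\mathbb Q$ in the cyclotomic tower; see [LPP, FL].

### New results

In Theorems A and B, the data $A$, $F$, $p$ and $F_\infty$ are arbitrary.

**Theorem A.** *Suppose that $s_n$ is bounded. Then there are an integer $d\ge1$ and rational numbers $\lambda$ and $\mu_i,\nu_i$ $(i\in\mathbb Z/d)$ such that*
$$e_n=\mu_i\,p^n+\lambda n+\nu_i\qquad\text{for all large } n\equiv i \pmod d .$$

In the ordinary case, boundedness of $s_n$ is equivalent to Mazur's cotorsion hypothesis. The next theorem does not need it. Let $\zeta_n$ be a primitive $p^n$-th root of unity, $O_n=\mathbb Z_p[\zeta_n]$, and $\phi$ Euler's function. Let
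$$A_n=\ker\big(\operatorname{Tr}:\operatorname{Res}_{F_n/F}A\to\operatorname{Res}_{F_{n-1}/F}A\big).$$
This abelian variety is the twist of $A$ by the characters of order $p^n$ of the tower [MRS]. It has an action of $\mathbb Z[\zeta_n]$.

**Theorem B.** *There is $d\ge 1$ with the following property. For each class modulo $d$ there are integers $r,t\geq 0$ and rational numbers $\mu_j,\lambda_j$ such that, for all large $n$ in that class,*
$$\operatorname{Sel}(A_n/F)^\vee\cong O_n^{\,r}\oplus\bigoplus_{j=1}^t O_n/(\zeta_n-1)^{\mu_j\phi(p^n)+\lambda_j}.$$
*In particular $(s_n-s_{n-1})/\phi(p^n)$ is eventually periodic. Moreover $e_n=O(p^n)$.*

**Corollary C.** *Let $E/\mathbb Q$ be any elliptic curve, and take the cyclotomic tower.*

1. *The formula of Theorem A holds for $E$ over every abelian field $F$, for every $p$.*
2. *If $F=\mathbb Q$ and $p\ge5$, it holds with $d=2$.*
3. *Let $p$ be odd, and let $\chi$ be a character of order $p^n$ of the tower over $\mathbb Q$, with Gauss sum $\mathfrak g(\chi)$. For $n\gg0$, the valuation of $\mathfrak g(\chi)L(E,\bar\chi,1)/\Omega_E$ is $\mu_\pm+\lambda_\pm/\phi(p^n)$, with rational constants depending on $\pm=(-1)^n$. If the reduction is additive, the $n$-th Mazur–Tate element has $\lambda$-invariant $a_\pm p^n+b_\pm$ for $n\gg0$.*

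We do not compute the constants. When $s_n$ is unbounded, as in [LLM], we obtain an exact formula for the twists $A_n$ but only a bound for $e_n$. So the theorem of [LLM] is not a special case of ours.

### Method

The earlier non-ordinary formulas rest on explicit local constructions, such as points with trace relations. We replace these by Theorem 4.1. It says that, along any ramified $\mathbb Z_p$-extension, the dual exponentials of an Iwasawa class are, up to universal factors, the Hodge–Tate projections of the values of one overconvergent Witt vector. The periodicity in $n$ then comes from Frobenius.

The precedents are the cyclotomic reciprocity law of Cherbonnier–Colmez [CC] and the study of local resolvents in [BKO2]. The global arguments adapt those of Kobayashi [Ko, §10] and Nekovář [Ne].

## 2. Notation

A sequence is **regular** if it equals $\alpha_np^n+\beta_n$ for $n\gg0$, where $\alpha_n,\beta_n\in\mathbb Q$ are periodic in $n$. We write $a_n\approx b_n$ if $a_n-b_n$ is regular, and $\nabla a_n=a_n-a_{n-1}$. Theorem A says exactly that $\nabla e_n\approx0$.

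Let $C=\mathbb C_p$, with $v(p)=1$. Let $S=C^\flat$ and $\varepsilon=(1,\zeta_1,\zeta_2,\dots)\in S$. Put
$$\Lambda=\mathbb Z_p[[X]],\quad \omega_n=(1+X)^{p^n}-1,\quad \Phi_n=\omega_n/\omega_{n-1},\quad \Lambda_n=\Lambda/\omega_n,\quad O_n=\Lambda/\Phi_n .$$
Given a homomorphism $\kappa$ from a Galois group to $\mathbb Z_p$, we let the group act on $\Lambda$ by $(1+X)^\kappa$. It then acts on $O_n$ by $\chi_n=\zeta_n^\kappa$. The cyclotomic character has Hodge–Tate weight $1$.

We use the standard period rings [FF; KL, §5]. Let $R$ be the tilt of a perfectoid algebra $R^\sharp$, with spectral valuation $v$. For $x=\sum_{k\gg-\infty}p^k[x_k]$ with the $x_k\in R$ bounded, put
$$v_r(x)=\inf_k\,(k+rv(x_k)),\qquad \theta_n(x)=\theta(\varphi^{-n}x)=\sum_k p^k(x_k^{1/p^n})^\sharp .$$
For a compact interval $I\subset(0,1]$, let $\mathbf B^I(R)$ be the completion for $v_I=\min_{r\in I}v_r$. Frobenius is an isometry $\mathbf B^I(R)\to\mathbf B^{I/p}(R)$. The map $\theta_n$ extends to $\mathbf B^I(R)\to R^\sharp$ when $p^{-n}\in I$.

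Let $\mathbf B^\dagger\subset W(S)[1/p]$ be the ring of series with $k+rv(x_k)\to\infty$ for some $r>0$. A compatible family of elements of $\mathbf B^I(S)$, for $I\subset(0,r_0]$, comes from $\mathbf B^\dagger$ if its valuations $v_r$ are bounded below [KL, §5.2]. If $0\ne x\in\mathbf B^\dagger$ has leading term $p^k[x_k]$, then
$$v(\theta_nx)=k+v(x_k)p^{-n}\qquad(n\gg0).\tag{2.1}$$
We embed $\Lambda$ in $\mathbf B^\dagger$ by $X\mapsto[\varepsilon]-1$, so that $\theta_n(X)=\zeta_n-1$.

## 3. Interpolation of resolvents

In §§3–4, $L\subset C$ is a finite extension of $\mathbb Q_p$ with residue field $k$, and $\kappa:G_L\to\mathbb Z_p$ cuts out a totally ramified $\mathbb Z_p$-extension $L_\infty=\bigcup L_j$. Let $H=\ker\kappa$. Let $\gamma$ generate $G_L/H$, with $\kappa(\gamma)=p^a$. The field $\widehat L_\infty$ is perfectoid, and by [Ta, §3.1]
$$v(\operatorname{Tr}_{L_j/L}y)\ge v(y)+j-O(1).\tag{3.1}$$
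For $y\in L_j$ with $j\ge n$, the resolvent
$$\rho_n(y)=p^{-j}\sum_{i=0}^{p^j-1}\chi_n(\gamma)^i\,\gamma^i(y)$$
is independent of $j$. It factors through Tate's normalized trace to $L_n$. It therefore extends to a continuous nonzero $L$-linear map $\widehat L_\infty\to C$.

### A disc on the Fargues–Fontaine curve

Let $\mathbf A=W(\mathcal O_S)\otimes_{W(k)}\mathcal O_L$. The kernel of $\theta:\mathbf A\to\mathcal O_C$ is generated by $\xi=\pi-[\pi^\flat]$, for a uniformizer $\pi$. Since $[\varepsilon]-1$ is a uniformizer of $B_{\rm dR}^+$, we have $[\varepsilon]-1=\xi\alpha$ with $\theta(\alpha)\neq0$. Fix an integer $m>\max(1,v(\theta\alpha))$.

Let $B^+$ be the $p$-adic completion of $\mathbf A[\xi/p^m]=\mathbf A[w]/(p^mw-\xi)$, and put $B=B^+[1/p]$. Then $B^+$ has no $p$-torsion, and
$$B^+/p^m=(\mathcal O_C/p^m)[w],\qquad B/\xi=C .$$

Since $[p^\flat]/p\in1+pB^+$, all nonzero Teichmüller elements are units in $B$. An element $b\in\mathbf A$ with $v(\theta b)<m$ is also a unit in $B$. Indeed $b\equiv[x]\pmod\xi$ with $v(x)<m$, and $\xi/[x]$ is topologically nilpotent. Applying this to $\alpha$ and to each $\Phi_i([\varepsilon]-1)$ gives
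$$[\varepsilon]^{p^i}-1\in\xi B^\times\qquad(i\ge0).\tag{3.2}$$

Every nonzero $b\in B$ has the form $[x]b'$, where $x\in S^\times$ and $b'\in B^+$ has nonzero image in $\overline{\mathbb F}_p[w]$. To see this, scale $b$ into $B^+\setminus pB^+$ and take a coefficient of $b\bmod p$ of least valuation. As $\overline{\mathbb F}_p[w]$ is a domain, $v(b)=v(x)$ defines a valuation on $B$ with unit ball $B^+$. Let $K$ be the completion of the fraction field of $B$.

### Its perfectoid cover

Put $B_j=B\otimes_LL_j$ and $K_j=K\otimes_LL_j$. On these rings, let $v_\otimes$ be the least valuation of the coordinates in an $\mathcal O_L$-basis of $\mathcal O_{L_j}$. Let $v(f)=\lim_i v_\otimes(f^i)/i$ be the spectral valuation. Let $B_\infty$ be the $v_\otimes$-completion of $\bigcup B_j$.

The $p$-adic completion of $W(\mathcal O_S)\otimes_{W(k)}\mathcal O_{L_\infty}$ is flat over $\mathcal O_{\widehat L_\infty}$, and reduces to $\mathcal O_S\otimes_k\mathcal O_{L_\infty}/p$. Since $\mathcal O_S$ is perfect, inverting $p$ gives a perfectoid $\widehat L_\infty$-algebra [Sc, Lemma 5.6]. Its rational localization at $|\xi|\le|p^m|$ is $B_\infty$. So $B_\infty$ is perfectoid [Sc, Theorem 6.3].

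In particular $B_\infty$ is uniform: $v\le v_\otimes+O(1)$ on $B_j$, uniformly in $j$. By homogeneity and density the same holds on $K_j$. With (3.1) this gives
$$v(\operatorname{Tr}_{K_j/K}f)\ge v(f)+j-O(1)\qquad(f\in K_j).\tag{3.3}$$

Let $R=B_\infty^\flat$. It contains $\widehat L_\infty^\flat$. It also contains a copy of $S$, fixed by $\gamma$, on which $x^\sharp=[x]\in B$. Extend $\rho_n$ to a continuous $B$-linear map $B_\infty\to B/\xi=C$. Put $q_n=[\varepsilon^{p^{a-n}}]\in B$. Then $\rho_n\circ(q_n\gamma-1)=0$.

**Lemma 3.1.** *If $n$ is large, then $v((q_n\gamma-1)f)\le v(f)+\frac13$ for all $j$ and all $f\in B_j$.*

*Proof.* Suppose that $f$ violates the inequality. The algebra $K_j$ is a product of complete fields, permuted transitively by $\gamma$, and $v$ is the minimum of their valuations. The set of factors where $f$ attains this minimum is $\gamma$-stable, so it contains every factor. Hence $f$ is invertible in $K_j$, and
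$$q_n\,\gamma(f)/f=1+u,\qquad v(u)>\tfrac13 .$$
Take the norm to $K$ and then the logarithm:
$$p^{j-n}\log q_0=\operatorname{Tr}_{K_j/K}\log(1+u).$$
Now $v(\log(1+u))$ has a lower bound depending only on $p$. By (3.3), $v(\log q_0)-n$ is bounded below independently of $n,j,f$. But $\log q_0\ne0$ by (3.2). So $n$ is bounded. ∎

**Lemma 3.2.** *There are $0\neq x\in\mathcal O_S$ and $e\in R^\circ$ with*
$$xR^\circ\subset\mathcal O_S\,e+(\varepsilon^{p^a}\gamma-1)R^\circ .$$

*Proof.* Fix $n$ as in Lemma 3.1, and let $j\geq n$. By the normal basis theorem and (3.2), the cokernel of $q_n\gamma-1$ on $B_j$ is $B/(q_n^{p^j}-1)=C$. Hence its image is $B_j\cap\ker\rho_n$.

Choose $f_0\in\bigcup B_j$ with $v(f_0)\ge0$ and $v(\rho_nf_0)\le\frac13+\inf v(\rho_nB_\infty^\circ)$. Let $f\in\bigcup B_j$ have $v(f)\ge0$. There is $s\in S$ with $v(s)\ge-\frac13$ and $\rho_n(f-[s]f_0)=0$. Thus
$$f=[s]f_0+(q_n\gamma-1)f',$$
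and $v(f')\ge-\frac23$ by Lemma 3.1.

Such $f$ represent all classes in $B_\infty^\circ/p=R^\circ/p^\flat$. Let $e_0\in R^\circ$ lift the class of $f_0$, and take $x_0\in S$ of valuation $\frac23$. Then
$$x_0R^\circ\subset\mathcal O_Se_0+(\varepsilon^{p^{a-n}}\gamma-1)R^\circ+p^\flat R^\circ .$$
Since $v(p^\flat/x_0)>0$, successive approximation removes the last summand. Finally, raise to the power $p^n$. ∎

**Proposition 3.3.** *There are $r_0=p^{-n_0}$, constants $c_n\in C^\times$ $(n\ge n_0)$, and compatible $W(\mathcal O_S)$-linear maps $\ell:\mathbf B^I(R)\to\mathbf B^I(S)$ for $I\subset(0,r_0]$, such that*
$$v_I(\ell f)\ge v_I(f)-1,\qquad \rho_n(\theta_nf)=c_n\,\theta_n(\ell f)\quad(p^{-n}\in I).$$

*Proof.* Take $x,e$ from Lemma 3.2. Choose $r_0\le 1$ with $r_0v(x)\le\frac12$, and put $c_n=\rho_n(\theta_n[e])$. For $f\in W(R^\circ)$ the lemma gives
$$[x]f=s_0[e]+([\varepsilon^{p^a}]\gamma-1)f'+pf_1,$$
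with $s_0\in W(\mathcal O_S)$ and $f',f_1\in W(R^\circ)$. Repeat with $f_1$, and so on, and put
$$\ell f=\sum_{k\ge0}p^k[x]^{-k-1}s_k\in\mathbf B^\dagger .$$
For $r\le r_0$ the series converges for $v_r$, and $v_r(\ell f)\ge-1$.

The map $\rho_n\theta_n$ is bounded on $W(R^\circ)$ and kills the middle term above. So $\rho_n(\theta_nf)=c_n\theta_n(\ell f)$ for $n\ge n_0$. As $\theta_n$ maps $W(R^\circ)$ onto $B_\infty^\circ$, this forces $c_n\ne0$.

By (2.1) these identities determine $\ell f$. Hence $\ell$ is well defined and $W(\mathcal O_S)$-linear. Extend it by inverting $p$ and $[p^\flat]$. Applying linearity to each term $p^k[x_k]$ gives $v_r(\ell f)\ge v_r(f)-1$. So $\ell$ extends to $\mathbf B^I(R)$ by continuity. ∎

## 4. The Coleman map

Let $V$ be a semistable representation of $G_L$ with Hodge–Tate weights in $\{0,1\}$, and let $T\subset V$ be a stable lattice. Put $\Omega=(V\otimes C)^{G_L}$. Let $\operatorname{pr}:V\otimes C\to\Omega\otimes_LC$ be the projection to weight $0$.

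We use Kato's description of the dual exponential [Ka1, II.1]. For $M/L$ finite, the image of $z\in H^1(M,V)$ in $H^1(M,V\otimes C)$ is $\exp^*(z)\cdot\log\chi_{\rm cyc}$, with $\exp^*(z)\in\Omega\otimes_LM$. For any $j\geq n$, define $\mathcal E_n$ as the composite
$$H^1(L,T\otimes\Lambda)\to H^1(L,T\otimes O_n)\xrightarrow{\rm res}H^1(L_j,V)\otimes O_n\xrightarrow{\exp^*}\Omega\otimes_LL_j\otimes O_n\to\Omega\otimes_LC .$$

**Theorem 4.1.** *There are $c'_n\in C^\times$, depending only on $(L,\kappa)$, with the following property. For every such $V$ and every $z\in H^1(L,T\otimes\Lambda)$, there is $\operatorname{Col}(z)\in V\otimes\mathbf B^\dagger$ with*
$$\mathcal E_n(z)=c'_n\operatorname{pr}\big(\theta_n\operatorname{Col}(z)\big)\qquad(n\gg0).$$

*Proof.* Choose $\varpi\in\widehat L_\infty^\flat$ such that $\varpi^\sharp/p$ is a principal unit. Put $\eta=\log(\varpi^\sharp/p)\in\widehat L_\infty$.

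**Step 1: dual exponentials are resolvents.** By almost purity, the maximal ideal of $\widehat L_\infty^\flat$ kills $H^1(H,T/p\otimes\mathcal O_S)$. Lift modulo successive powers $p^k$, at the cost of a factor $[\varpi^{1/p^k}]$ each time. This shows that $[\varpi]$ kills $H^1(H,T\otimes W(\mathcal O_S))$.

Represent $z$ by a cocycle, and put $M=T\otimes[\varpi]^{-1}W(\mathcal O_S)$. Since $H$ acts trivially on $\Lambda$, we can work coefficient by coefficient to find $b\in M[[X]]$ such that $z-\partial b$ vanishes on $H$. Its value at $\gamma$ is a series $\sum y_iX^i$ with $y_i\in M^H$.

Apply $\operatorname{pr}\circ\theta_n$ to the coefficients and reduce modulo $\Phi_n$. We obtain a continuous cocycle of $G_L/H$ with values in $\Omega\otimes_L\widehat L_\infty\otimes O_n$. If $y$ is its value at $\gamma$, its value at $\gamma^{p^j}$ is $\sum_{i<p^j}\chi_n(\gamma)^i\gamma^iy$.

By [Ta, §3], a cocycle of $\operatorname{Gal}(L_\infty/L_j)$ in $\widehat L_\infty$ is cohomologous to $p^{-a-j}\kappa$ times the normalized trace to $L_j$ of its value at $\gamma^{p^j}$. Also $p^{-a}\kappa=\beta\log\chi_{\rm cyc}$ in the line $H^1(L,C)$, for some $\beta\in L^\times$. Therefore
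$$\mathcal E_n(z)=\beta\sum_i(\zeta_n-1)^i\,\rho_n(\operatorname{pr}\theta_ny_i).\tag{4.1}$$

**Step 2: the comparison theorem.** Let $D=D_{\rm st}(V)$, formed with $u=\log[\varpi]$, $N=-d/du$ and $\theta(u)=\eta$. Embed $V$ in $(D\otimes\mathbf B^I(S)[u])^{N=0}$, and set $u=0$. This gives an injection
$$\iota:V\otimes\mathbf B^I(S)\to D\otimes_{W(k)}\mathbf B^I(S)$$
commuting with $\varphi$ and $H$. The original embedding is $\exp(uN)\iota$.

The bundle attached to $V$ is the modification of the bundle attached to $D$ along the Hodge filtration [Be; FF, Ch. 10]. For weights $0$ and $1$, where $\Omega=\operatorname{Fil}^0D_L$, this says that the image of $\iota$ is
$$\{y:\ \exp(\eta N)\,\theta_ny\in\Omega\otimes_LC\ \text{ whenever }p^{-n}\in I\},\tag{4.2}$$
and that
$$\exp(\eta N)\,\theta_n\iota=\operatorname{pr}\theta_n .$$
Here $\theta_n=\theta\varphi^{-n}$, with $\varphi$ acting on both factors. Also $\mathbf B^I(S)^H=\mathbf B^I(\widehat L_\infty^\flat)$ by [FF, Ch. 7].

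**Step 3: applying $\ell$.** The element $\varpi$ has two images $\varpi_1,\varpi_2$ in $R$, through $\widehat L_\infty^\flat$ and through $S$. Their untilts are $\varpi^\sharp$ and $[\varpi]$, and both lie in $p(1+B_\infty^{\circ\circ})$. So $u'=\log[\varpi_1/\varpi_2]$ converges in every $\mathbf B^I(R)$. Since $\varphi u'=pu'$, the operator $\exp(u'N)$ commutes with $\varphi$. Define
$$\ell_D=(1\otimes\ell)\circ\exp(u'N):\ D\otimes\mathbf B^I(\widehat L_\infty^\flat)\to D\otimes\mathbf B^I(S).$$

We have $\theta(u')=\eta-\log([\varpi]/p)$. The second term lies in $B$ and reduces to $\eta$ modulo $\xi$. Proposition 3.3 and the $B$-linearity of $\rho_n$ give
$$c_n\exp(\eta N)\,\theta_n(\ell_Dy)=\rho_n\big(\exp(\eta N)\,\theta_ny\big).$$
If $y$ lies in (4.2), the right side lies in $\Omega\otimes_LC$, because $\rho_n$ is $L$-linear. So $\ell_Dy$ also lies in (4.2). We obtain a map $\ell_V=\iota^{-1}\ell_D\iota$ from $(V\otimes\mathbf B^I(S))^H$ to $V\otimes\mathbf B^I(S)$, with
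$$\rho_n(\operatorname{pr}\theta_ny)=c_n\operatorname{pr}\theta_n(\ell_Vy).\tag{4.3}$$

**Step 4: boundedness.** Use $T$ to define valuations on $V\otimes\mathbf B^I(S)$. Let $J=[1/p,1]$. For $n\ge n_0$, the operators
$$\varphi^{-n}\ell_D\varphi^n=(1\otimes\varphi^{-n}\ell\varphi^n)\exp(u'N)$$
on $D\otimes\mathbf B^J(\widehat L_\infty^\flat)$ are uniformly bounded, by Proposition 3.3. On $J$, the map $\iota$ is an injection of Banach spaces with closed image, so it has a bounded inverse on that image. Finally $\varphi^n$ is an isometry $V\otimes\mathbf B^J(S)\to V\otimes\mathbf B^{J/p^n}(S)$. Hence $\ell_V$ is bounded on $J/p^n$, uniformly in $n$.

The $y_i$ satisfy $v_r(y_i)\ge-1$ for all $r\le1$. Thus
$$\operatorname{Col}(z)=\sum_i([\varepsilon]-1)^i\,\ell_V(y_i)$$
converges on every $I\subset(0,r_0]$, with valuations bounded below. It therefore lies in $V\otimes\mathbf B^\dagger$. By (4.1) and (4.3), the theorem holds with $c'_n=\beta c_n$. ∎

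## 5. Periodicity of valuations

Let $\breve{\mathbb Q}_p=W(\overline{\mathbb F}_p)[1/p]$, with Frobenius $\sigma$.

**Lemma 5.1.** *Let $U$ be a Hodge–Tate representation of a $p$-adic field in which weight $0$ has multiplicity one. Let $\operatorname{pr}:U\otimes C\to C$ be a nonzero equivariant linear form, and let $x\in U\otimes\mathbf B^\dagger$. There is $d$ such that, on each class modulo $d$, one of the following holds:*

* *$\operatorname{pr}(\theta_nx)=0$ for all large $n$;*
* *$v(\operatorname{pr}\theta_nx)=\mu+\lambda p^{-n}$ for all large $n$, with $\mu,\lambda\in\mathbb Q$.*

*If $v\circ\operatorname{pr}$ is $\sigma^2$-invariant on $\breve U=U\otimes\breve{\mathbb Q}_p$, one can take $d=2$.*

*Proof.* Consider the $\breve{\mathbb Q}_p$-span of the coordinates of $x$. Its intersection with $W(S)$ is a lattice whose reduction embeds in $S$. Since $S$ has residue field $\overline{\mathbb F}_p$, this lattice has a basis $x_l$ whose reductions $\bar x_l$ have distinct valuations. Write $x=\sum u_l\otimes x_l$ with $u_l\in\breve U$. Then
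$$\operatorname{pr}(\theta_nx)=\sum_l\operatorname{pr}(\sigma^{-n}u_l)\,\theta_n(x_l).$$

Elements of $C$ whose valuations are distinct modulo $\mathbb Z$ are linearly independent over $\breve{\mathbb Q}_p$. So the valuations of nonzero elements of $\operatorname{pr}(\breve U)$ fall into finitely many classes modulo $\mathbb Z$. By (2.1), the nonzero terms of the sum have distinct valuations for large $n$. Hence
$$v(\operatorname{pr}\theta_nx)=\min_l\big(v(\operatorname{pr}\sigma^{-n}u_l)+v(\bar x_l)p^{-n}\big).$$
It remains to show that $n\mapsto v(\operatorname{pr}\sigma^nu)\in\mathbb Q\cup\{\infty\}$ is periodic for each $u\in\breve U$.

The inertia group acts linearly on $\breve U$ and commutes with $\sigma$. An inertia-stable subspace is killed by $\operatorname{pr}$ exactly when none of its Jordan–Hölder factors has weight $0$. So $W=\breve U\cap\ker\operatorname{pr}$ is the largest stable subspace with no such factor. Some power $\sigma^f$ fixes the isomorphism class of every Jordan–Hölder factor of $\breve U$. Therefore $\sigma^fW=W$.

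On each coset of $f\widehat{\mathbb Z}$, the continuous function $\alpha\mapsto\operatorname{pr}(\sigma^\alpha u)$ is thus either identically zero or nowhere zero. Its valuation is then locally constant on $\widehat{\mathbb Z}$, hence periodic. ∎

## 6. Local volumes

Write $[M:M']$ for the relative $\mathbb Z_p$-length of two lattices. The next lemma controls Tamagawa numbers and Néron differentials, including the wildly ramified case. The truncation argument is in the spirit of Chai–Yu [CY].

**Lemma 6.1.** *Let $A$ be an abelian variety over a $p$-adic field $L$, let $\mathfrak l\subset\operatorname{Lie}A$ be an $\mathcal O_L$-lattice, and let $\bigcup L_n$ be any $\mathbb Z_p$-extension of $L$. Then $\nabla[\mathfrak l\otimes\mathcal O_{L_n}:\log A(L_n)]\approx0$.*

*Proof.* Give $\mathfrak l\otimes\mathcal O_{L_n}$ volume $1$, and transport this measure locally to $A(L_n)$ by the logarithm. The index in question equals $v(|A(L_n)_{\rm tors}|)-v(\operatorname{vol}A(L_n))$.

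Iwasawa's formula applies to any discrete $p$-primary module of the tower whose invariants at each level are finite. This handles the torsion. It also handles an unramified tower. There we may take $\mathfrak l=\operatorname{Lie}\mathcal A$ for the Néron model $\mathcal A$, and the volume is $|\mathcal A(k_n)|/|k_n|^{\dim A}$.

Now let the tower be ramified. After replacing $L$ by a layer, there is a finite Galois extension $L'/L$ with three properties: $A$ has split semistable reduction over $L'$; the tower $L'_n=L'L_n$ is totally ramified; and $G=\operatorname{Gal}(L'_n/L_n)$ is independent of $n$.

Let $\mathcal A$ be the connected Néron model over $\mathcal O_{L'}$. It commutes with base change. Let $\mathcal O\supset\mathfrak m$ be the integers and maximal ideal of $L'_n$. Put
$$P^i=\ker\big(\mathcal A(\mathcal O)\to\mathcal A(\mathcal O/\mathfrak m^i)\big),\qquad Q^i=\operatorname{Lie}\mathcal A\otimes\mathfrak m^i .$$
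We use two facts from [Ta, §3.2] and [Wi, §2].

* The different of $L'_n/L_n$ divides $\mathfrak m^c$, with $c$ independent of $n$. So some $\alpha\in\mathfrak m^{-c}$ has trace $1$.
* For fixed $i$ and large $n$, the norm identifies the rings $\mathcal O/\mathfrak m^i$ at consecutive levels, equivariantly for $G$, and is Frobenius on the residue field. So $\mathcal O/\mathfrak m^i$, as an algebra over the residue field with $G$-action, is eventually periodic in $n$. Hence so are the filtered $G$-modules $P^0/P^i$ and $Q^0/Q^i$.

*The identity component.* For $i>c$, the map $H^1(G,P^{i+c})\to H^1(G,P^i)$ is zero. Indeed, in $P^i/P^{2i}\cong Q^i/Q^{2i}$, a cocycle $(a_s)$ with values in $P^{i+c}$ is the coboundary of $-\sum_s s(\alpha)a_s$. Since $2i>i+c$, we can iterate. The same holds for $Q$. Consequently, for $i'\le i$, the groups $(P^{i'})^G$ and $(P^{i'}/P^{i+c})^G$ have the same image in $P^{i'}/P^i$, and likewise for $Q$.

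Take $i'=i-1>c$. Then $P^{i'}/P^{i+c}\cong Q^{i'}/Q^{i+c}$, so the filtrations of $(P^{c+1})^G$ and $(Q^{c+1})^G$ have equal successive indices. The logarithm identifies their deep terms. So the two groups have equal volume.

Next take $i'=0$ and $i=c+1$. The images of $(P^0)^G$ and $(Q^0)^G$ modulo $\mathfrak m^{c+1}$ are eventually periodic. Hence so is the ratio $\operatorname{vol}(P^0)^G/\operatorname{vol}(Q^0)^G$.

The $\mathcal O$-span of $(Q^0)^G$ contains $Q^c$. This follows from $x=\sum a_i^*\operatorname{Tr}(a_ix)$, where $a_i$ is a basis of $\mathcal O$ over $\mathcal O_{L_n}$ and $a_i^*$ is the dual basis. The colength of this span is therefore eventually periodic. So
$$-|G|\,v\big(\operatorname{vol}(Q^0)^G\big)=p^n[\mathfrak l\otimes\mathcal O_{L'}:\operatorname{Lie}\mathcal A]+[Q^0:\mathcal O\cdot(Q^0)^G]$$
is regular.

*The components.* By [SGA7, IX.11], the component group over $L'_n$ is $\Pi_n=p^{-n}Y^*/Y$, for fixed lattices $Y\subset Y^*$. Let $\Psi_n=A(L_n)/(P^0)^G\subset\Pi_n$. Taking traces gives
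$$p\Psi_{n+1}\subset\Psi_n\subset\Psi_{n+1},\qquad |G|\,\Pi_n^G\subset\Psi_n .$$
Let $\mathcal D\cong(\mathbb Q_p/\mathbb Z_p)^r$ be the divisible part of $\bigcup\Psi_n$. It has finite index. By the first inclusion, the integer $\operatorname{length}(\mathcal D\cap\Psi_n)-rn$ is nonincreasing. It is bounded below, because $\mathcal D[p^n]\subset\Pi_n^G$. So it is eventually constant, and $\nabla v(|\Psi_n|)=r$ for large $n$. ∎

## 7. Determinants of dual exponentials

Return to the global tower. Fix $\kappa:\operatorname{Gal}(F_\infty/F)\cong\mathbb Z_p$, and put $G_n=\operatorname{Gal}(F_n/F)$.

Let $M=(M_n)$ be a projective system of finitely generated $\mathbb Z_p$-modules whose transition maps eventually have finite kernel and cokernel. Put
$$\Delta M=\operatorname{length}\ker(M_n\to M_{n-1})-\operatorname{length}\operatorname{coker}(M_n\to M_{n-1}).$$
For a morphism $u$ of systems, put $\Delta u=\Delta\operatorname{coker}u-\Delta\ker u$ when both terms are defined. These quantities are additive in exact sequences and in compositions, respectively.

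**Lemma 7.1.** *(i) If $\mathbf M$ is a finitely generated torsion $\Lambda$-module, then $\Delta(\mathbf M/\omega_n)\approx0$ and $\Delta(\mathbf M[\omega_n])\approx0$. The second system has transition maps $\Phi_n$.*

*(ii) Let $\mathbf H^i$ be the semilocal cohomology of $T\otimes\Lambda$, or its global cohomology with restricted ramification. Suppose that $\mathbf H^2$ is torsion and that $\Lambda^h\to\mathbf H^1$ is injective with torsion cokernel. Then the induced map $u:\Lambda_n^h\to H^1(T\otimes\Lambda_n)$ has $\Delta u\approx0$.*

*Proof.* The first claim is [Ko, Lemma 10.5]. The module $\mathbf M[\omega_n]$ is eventually constant, and $\Phi_n$ then acts on it as $p$. Part (ii) follows from (i), the snake lemma, and the sequence
$$0\to\mathbf H^1/\omega_n\to H^1(T\otimes\Lambda_n)\to\mathbf H^2[\omega_n]\to0 .\qquad∎$$

Let $P$ be a set of places above $p$. Put $F_P=\prod_{w\in P}F_w$ and $F_{n,P}=F_n\otimes_FF_P$. We treat two cases together:

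* **(A)** $T=T_p(A^t)$, $g=\dim A$, and $\mathcal G_n=A(F_{n,P})$;
* **(M)** $T=\mathbb Z_p$, $g=1$, and $\mathcal G_n=\mathcal O_{F_{n,P}}^\times$.

Put $h=g[F_P:\mathbb Q_p]$, and fix an $F$-basis of the Lie algebra. By local duality, [BK, §3] and [Ka1, II.1], the map $\exp^*:H^1(F_{n,P},T)\to F_{n,P}^g$ has kernel $H^1_f$. Its image $H_n$ is the lattice dual to $\log\mathcal G_n$ under the trace form. Corestriction corresponds to the trace.

Let $d_n$ be the valuation of the discriminant of $F_{n,P}/\mathbb Q_p$, and let $b_n=[\mathcal O_{F_{n,P}}^g:\log\mathcal G_n]$. Then $\nabla b_n\approx0$. At completely split places this is clear. At other places it is Lemma 6.1 in case (A). In case (M) it holds because a local unit group has volume $1-|k|^{-1}$.

Extend each embedding $\tau:F\to C$ belonging to $P$ to $\overline F$. For $x\in F_{n,P}^g$ and a character $\chi$ of $G_n$, put
$$x(\chi)=\Big(\sum_{s\in G_n}\chi(s)\,\tau(sx)\Big)_\tau\in C^h .$$
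By Shapiro's lemma, a class $z\in\mathbf H=H^1(F_P,T\otimes\Lambda)$ is a compatible family $(z_n)$. Put $\mathcal E_n(z)=(\exp^*z_n)(\chi_n)$. Its $\tau$-component is the map $\mathcal E_n$ defined as in §4. That map is unchanged by restricting $z$ to a finite extension.

The map $\mathcal E_n$ is defined on $H^1(F_P,T\otimes O_n)$, and induces an isomorphism
$$\big(H^1(F_P,T\otimes O_n)/H^1_f\big)\otimes_{O_n}C\cong C^h.\tag{7.1}$$
Let $D_n:\bigwedge^h_\Lambda\mathbf H\to C$ be its determinant.

**Lemma 7.2.** *Let $z_1,\dots,z_h\in\mathbf H$ and $z=z_1\wedge\dots\wedge z_h$. Suppose $D_n(z)\ne0$ for large $n$. Then the induced map $u:\Lambda_n^h\to H_n$ satisfies, for large $n$,*
$$\Delta u=\phi(p^n)\,v(D_n(z))+\tfrac g2\nabla d_n+\nabla b_n .$$

*Proof.* Use the coordinates $x(\chi)$ on $H_n$, and the corresponding character values on $\Lambda_n^h$. They are compatible with the transition maps, and $u$ is block diagonal in them. The $\chi_n$-block has determinant $D_n(z)$. By Galois conjugation, all $\phi(p^n)$ blocks of order $p^n$ have determinants of the same valuation.

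For a lattice, let $\deg$ be the valuation of the determinant of the coordinates of a $\mathbb Z_p$-basis. Let $K$ and $K'$ be the kernels of $\Lambda_n^h\to\Lambda_{n-1}^h$ and $H_n\to H_{n-1}$. On these we use only the characters of order $p^n$. Let $l$ be the length of the cokernel of $H_n\to H_{n-1}$. Then
$$\nabla\deg\Lambda_n^h=\deg K,\qquad\nabla\deg H_n=\deg K'+l .$$
Compute the Euler characteristic of the square formed by $u_n$ and $u_{n-1}$, first by rows and then by columns:
$$\Delta u=[K':uK]-l=\phi(p^n)v(D_n(z))+\nabla(\deg\Lambda_n^h-\deg H_n).$$

The two coordinate systems are the same Fourier transform, applied to the group-ring coefficients and to the coordinates $\tau(sx)$. This transform cancels in the difference. In the coordinates $\tau(sx)$ the trace form is the standard one, and $\log\mathcal G_n$ has degree $\frac g2d_n+b_n$. Its dual $H_n$ has the opposite degree. ∎

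**Proposition 7.3.** *Take case (A), with $P$ the set of all places above $p$. There are $\mathbf c_n\in C^\times$ such that:*

1. *for every $z\in\bigwedge^h\mathbf H$, the sequence $D_n(z)/\mathbf c_n$ is eventually of the form $\operatorname{pr}(\theta_nx)$ of Lemma 5.1;*
2. *$\phi(p^n)v(\mathbf c_n)+\frac g2\nabla d_n\approx0$.*

*Proof.* Suppose the place of $\tau$ ramifies in $F_\infty$. Pass to a finite extension over which $A$ is semistable and the local tower is totally ramified. Apply Theorem 4.1 to the resulting representation $V_\tau=T\otimes\mathbb Q_p$, and call its constants $c_{n,\tau}$.

Let $P'$ be the set of unramified places in $P$. The rings $\mathcal O_{F_{n,P'}}$ have trace-compatible normal basis generators $\alpha_n$. Their resolvents $c_{n,\tau}=\sum_s\chi_n(s)\tau(s\alpha_n)$ are units. The $P'$-part of $H_n$ has bounded denominators. So for $z\in\mathbf H$ this part of $\exp^*z_n$ is $\Theta\cdot\alpha_n$, for a single $\Theta\in F_{P'}^g\otimes_{\mathbb Z_p}\Lambda$. The $\tau$-component of $\mathcal E_n(z)$ is then $c_{n,\tau}$ times that of $\theta_n\Theta$.

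Give $F_{P'}^g$ the trivial Galois action, and put
$$\mathbf V=F_{P'}^g\oplus\bigoplus_{\tau\text{ ramified}}V_\tau .$$
Over a large enough $p$-adic field, $\mathbf V$ has weights $0$ and $1$, and its weight $0$ part is $C^h$. Part 1 follows with $U=\bigwedge^h\mathbf V$ and $\mathbf c_n=\prod_\tau c_{n,\tau}^g$.

For part 2, the unramified places contribute a regular sequence. For the ramified places we use the fact that the constants in Theorem 4.1 do not depend on $V$. Take case (M), with $P$ the set of ramified places.

Now $\mathbf H$ has rank $h$ and $\mathbf H^2$ is torsion. Choose independent $z_1,\dots,z_h$, with wedge product $z$. Then $D_n(z)\ne0$ for large $n$. The group $H^1_f(F_{n,P},\mathbb Z_p)$ of unramified classes is eventually constant under restriction, and corestriction acts on it as $p$. So Lemma 7.1 gives $\Delta u\approx0$. Lemma 7.2 then gives
$$\phi(p^n)v(D_n(z))+\tfrac12\nabla d_n\approx0 .$$
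By Theorem 4.1 for $V=\mathbb Q_p$, we have $D_n(z)=\theta_n(x)\prod_\tau c_{n,\tau}$ for some nonzero $x\in\mathbf B^\dagger$. Now (2.1) proves part 2. ∎

## 8. Proofs of the main results

Take case (A) with $P$ the set of all places above $p$. Let $\Sigma$ consist of $P$, the infinite places, and the places of bad reduction. Let $G_\Sigma$ be the Galois group of the maximal extension of $F$ unramified outside $\Sigma$.

### Proof of Theorem B

The Tate module of $A_n^t$ is $T\otimes O_n$. By Poitou–Tate duality,
$$\operatorname{Sel}(A_n/F)^\vee=\operatorname{coker}\Big(\bigoplus_{w\in\Sigma}H^1_f(F_w,T\otimes O_n)\to H^2_c(G_\Sigma,T\otimes O_n)\Big),$$
where $H^1_f=H^1$ for $w\nmid p$.

Consider the map $\bigoplus_{w\in\Sigma}R\Gamma(F_w,T\otimes\Lambda)\to R\Gamma_c(G_\Sigma,T\otimes\Lambda)[1]$. All cohomology groups are finitely generated, and $\Lambda$ is a regular local ring. After truncating in a high degree, we can therefore represent it by a map $\mathcal P\to\mathcal Q$ of bounded complexes of finite free $\Lambda$-modules.

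Let $M_n\subset\mathcal P^1\otimes O_n$ be the module of cocycles whose classes lie in $\bigoplus H^1_f$. The dual Selmer group is the quotient of the $1$-cocycles of $\mathcal Q\otimes O_n$ by the image of
$$\alpha_n:M_n\oplus(\mathcal Q^0\otimes O_n)\to\mathcal Q^1\otimes O_n .$$
Here $\alpha_n$ is induced by a fixed $\Lambda$-linear map $\alpha:\mathcal P^1\oplus\mathcal Q^0\to\mathcal Q^1$. The cocycles form a direct summand of eventually constant rank. So it suffices to determine the ideals of minors of $\alpha_n$.

Let $\partial_1,\dots,\partial_b$ be a maximal independent set of coordinates of $\partial:\mathcal P^1\to\mathcal P^2$. Choose a $\Lambda$-linear map $\psi:\mathcal P^1\to\ker\partial$ which is a nonzero scalar on $\ker\partial$. For large $n$, (7.1) shows that the $b+h$ linear forms given by the $\partial_i$ and by $\mathcal E_n\psi$ are independent, with common kernel $M_n\otimes C$. Let $\mathsf E_n$ be their matrix, extended by zero on $\mathcal Q^0$.

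Let $m_k(n)$ be the least valuation of a maximal minor of a matrix obtained by adding $k$ rows of $\alpha$ to $\mathsf E_n$. We claim that the ideal of $k\times k$ minors of $\alpha_n$ has valuation $m_k(n)-m_0(n)$. Both quantities are independent of the basis of $(\mathcal P^1\oplus\mathcal Q^0)\otimes O_n$. The claim is clear in a basis adapted to the direct summand $M_n\oplus(\mathcal Q^0\otimes O_n)$.

By Laplace expansion, each of these finitely many maximal minors is $D_n(z)$, for some $z\in\bigwedge^h\mathbf H$ independent of $n$. Apply Proposition 7.3(1) and Lemma 5.1; the factor $\mathbf c_n$ cancels. On each class modulo some $d$, and for large $n$, the difference $m_k(n)-m_0(n)$ is either always infinite or of the form $\mu+\lambda p^{-n}$. This proves the structure statement.

The map $x\mapsto(px-\operatorname{Tr}x,\operatorname{Tr}x)$ is an isogeny from $\operatorname{Res}_{F_n/F}A$ to $A_n\times\operatorname{Res}_{F_{n-1}/F}A$. So $s_n-s_{n-1}=r\,\phi(p^n)$. Its composite with addition is $p$. Hence multiplication by $p$ on the torsion of $\operatorname{Sel}(A/F_n)^\vee$ factors through a group of length $e_{n-1}+O(p^n)$. The kernel of multiplication by $p$ has dimension at most
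$$\dim H^1(G_\Sigma,A[p]\otimes\Lambda_n)\le p^n\dim H^1(G_\Sigma,A[p]).$$
Thus $e_n\le e_{n-1}+O(p^n)$, and so $e_n=O(p^n)$. ∎

### Proof of Theorem A

Put
$$Z_n=H^1(G_\Sigma,T\otimes\Lambda_n),\qquad Y_n=H^2(G_\Sigma,T\otimes\Lambda_n),\qquad \mathcal X_n=\operatorname{Sel}(A/F_n)^\vee .$$
Let $\mathcal S_n$ be the compact Selmer group of $A^t/F_n$. Poitou–Tate duality gives an exact sequence of projective systems
$$0\to\mathcal S_n\to Z_n\to H_n\to\mathcal X_n\to Y_n\to\bigoplus_{w\in\Sigma}H^2(F_w,T\otimes\Lambda_n)\to A(F_n)[p^\infty]^\vee\to0 .$$

*The last three terms.* Each has the form $\mathbf M/\omega_n$ with $\mathbf M$ finitely generated. For $Y_n$ this uses that $H^3(G_\Sigma,T\otimes\Lambda)$ has no $\omega_n$-torsion: it is zero for odd $p$, and free over $\Lambda/2$ for $p=2$. The last two terms are finite, and $Y_n$ has bounded rank because $s_n$ is bounded. So all three modules $\mathbf M$ are torsion, and these terms have $\Delta\approx0$.

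*The Selmer terms.* The kernel of $\operatorname{Sel}(A/F_m)\to\operatorname{Sel}(A/F_\infty)$ lies in $H^1(F_\infty/F_m,A(F_\infty)[p^\infty])$. This group is finite, since the corresponding $H^0$ is finite. As $s_n$ is eventually constant, restriction is eventually an isomorphism on the divisible parts of the Selmer groups. Hence $\Delta\mathcal X=\nabla e_n$ for large $n$.

The same argument for $A^t$ shows that corestriction on $\mathcal S_n/\mathrm{tors}$ is eventually $p$ times an isomorphism. The torsion subgroup $A^t(F_n)[p^\infty]$ obeys Iwasawa's formula. So $\Delta\mathcal S\approx0$, and we obtain
$$\nabla e_n\approx\Delta(Z_n\to H_n).$$

*The remaining map.* Since $Z_n$ has rank $hp^n+O(1)$, the module $H^1(G_\Sigma,T\otimes\Lambda)$ has rank $h$. Choose $h$ independent elements, and let $z$ be the wedge product of their localizations. The cokernel of $\Lambda_n^h\to H_n$ has bounded rank, so $D_n(z)\ne0$ for large $n$. Lemmas 7.1, 7.2 and 6.1 and Proposition 7.3(2) now give
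$$\nabla e_n\approx\Delta(\Lambda_n^h\to H_n)\approx\phi(p^n)v(D_n(z))+\tfrac g2\nabla d_n\approx\phi(p^n)\,v\big(D_n(z)/\mathbf c_n\big).$$
The last sequence is regular, by Proposition 7.3(1) and Lemma 5.1. ∎

### Proof of Corollary C

(1) Rohrlich proved that only finitely many of the relevant twisted $L$-values vanish. Kato proved that nonvanishing implies finiteness of the corresponding part of the Selmer group. See [Ka2, Theorems 13.5 and 14.2]. So $s_n$ is bounded.

(2) For $F=\mathbb Q$, a period greater than one enters the proof of Theorem A only through Lemma 5.1, with $U=V_pE$, and through Lemma 6.1.

Let $p$ be odd. The image of inertia in $\mathrm{GL}_2(\mathbb Z_p)$ contains an element of order prime to $p$ whose determinant generates $\mu_{p-1}$. It is not scalar, since its determinant is not a square. So it has an eigenbasis $u_1,u_2$ over $\mathbb Q_{p^2}$, with eigenvalues distinct modulo $p$. It preserves $v\circ\operatorname{pr}$, and its eigenprojectors are integral polynomials in it. Therefore
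$$v\big(\operatorname{pr}(a_1u_1+a_2u_2)\big)=\min_i\big(v(a_i)+v(\operatorname{pr}u_i)\big)\qquad(a_i\in\breve{\mathbb Q}_p).$$
This is $\sigma^2$-invariant, so Lemma 5.1 holds with $d=2$.

Now let $p\ge5$, and take a minimal equation $y^2=x^3+ax+b$. The local tower is totally ramified of degree prime to $6$, so good, multiplicative and additive reduction each persist. The Tamagawa number is prime to $p$, except in the split multiplicative case, where it is a constant times $p^n$. The Néron differential changes by the uniformizer to the power $\lfloor p^n\min(v(a)/4,v(b)/6)\rfloor$. Since $p^2\equiv1\pmod{12}$, Lemma 6.1 also holds with period $2$.

(3) Kato's zeta element gives $z\in\mathbf H$ such that $D_n(z)$ is a fixed nonzero multiple of $L(E,\chi_n,1)/\Omega_E$ [Ka2, Theorem 12.5]. This is nonzero for large $n$. We have $\frac12\nabla d_n=\frac{n+1}2\phi(p^n)=\phi(p^n)v(\mathfrak g(\chi))$. The first claim now follows from Proposition 7.3 and the argument in (2).

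At an additive prime, the Mazur–Tate element $\vartheta_n$ projects to zero at level $n-1$, because $a_p=0$ and $p$ divides the level. So $\vartheta_n=\omega_{n-1}f$ with $\deg f<\phi(p^n)$. It follows that
$$\phi(p^n)\,v(\chi(\vartheta_n))=\phi(p^n)\mu(\vartheta_n)+\lambda(\vartheta_n),\qquad p^{n-1}\le\lambda(\vartheta_n)<p^n .$$
Since $\chi(\vartheta_n)=\mathfrak g(\chi)L(E,\bar\chi,1)/\Omega_E$, the first claim shows that $\mu(\vartheta_n)$ is eventually constant on each parity class. The formula for $\lambda(\vartheta_n)$ follows. ∎
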